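\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hy}{\mathbb H}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Disappearance of cusp forms]{Unitary twists, cusp monodromy, and disappearance of Maass cusp forms in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

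\begin{abstract}
We show that every cofinite Kleinian group with cusps has a finite-dimensional unitary representation whose twisted Laplacian has no embedded eigenvalue. In particular, this twist carries only finitely many Maass cusp forms. In each dimension $n\geq3$, the same holds for some group in every commensurability class of non-uniform arithmetic lattices. For the complement of a closed chain with at least five components, almost every character that is trivial at a given cusp carries no cusp form at all. Thus the disappearance of cusp forms that Phillips and Sarnak predicted for surfaces occurs in all dimensions in which Mostow rigidity holds. No hypothesis on eigenvalue multiplicities or on values of $L$-functions is used.
\end{abstract}

\maketitle

\section{Introduction}

Maass cusp forms are the bound states of a hyperbolic manifold with cusps. All but finitely many of their eigenvalues lie in the continuous spectrum, which makes their existence a delicate matter. In this article we prove that, in every dimension $n\geq3$, a unitary twist can remove all of these embedded eigenvalues.

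\subsection*{Motivation}

Let $\Gamma$ be a non-uniform lattice in the isometry group of hyperbolic space $\Hy^n$, and put $d=n-1$. For a finite-dimensional unitary representation $\chi$ of $\Gamma$, let $\Delta_\chi$ be the Laplacian on $\chi$-equivariant functions. If the stabilizer of some cusp fixes a nonzero vector, then $\Delta_\chi$ has continuous spectrum $[d^2/4,\infty)$. We call the $L^2$-eigenvalues in this half-line \emph{embedded}. Their eigenfunctions are cusp forms, and they account for the non-real zeros of the twisted Selberg zeta function on the critical line $\Rea s=d/2$; see \cite{GP}.

For $n=2$, Pohl and Wabnitz \cite{PW} represent twisted Selberg zeta functions of a large class of orbisurfaces as Fredholm determinants of transfer operators. Their construction belongs to a program that identifies cusp forms with eigenfunctions of such operators. The cohomological part of this program has recently been extended to all symmetric spaces of rank one \cite{BCMP}. These correspondences leave a basic question open: for a given pair $(\Gamma,\chi)$, are there any embedded eigenvalues to be described?

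For congruence subgroups of the modular group, Selberg proved that the cusp forms obey Weyl's law. Phillips and Sarnak \cite{PS1} conjectured that this is exceptional, and that a generic surface has only finitely many cusp forms; see \cite{Pe} for a recent survey. In \cite{PS2} they studied the analogous question for deformations of a character. Wolpert \cite{Wo} and Luo \cite{Lu} obtained strong results in this direction under hypotheses on eigenvalue multiplicities. Hillairet and Judge \cite{HJ} proved the absence of embedded Neumann eigenvalues for generic hyperbolic triangles with one cusp. Colin de Verdi\`ere \cite{CV} had proved it earlier for generic surfaces of variable curvature.

For $n\geq3$ the lattice cannot be deformed, so only the twist can vary. To our knowledge, no pair $(\Gamma,\chi)$ in these dimensions was known to have only finitely many cusp forms.

\subsection*{Main results}

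Below, ``almost every'' refers to Haar measure.

\begin{theorem}\label{A}
Let $\Gamma$ be a cofinite Kleinian group with cusps. Then $\Gamma$ has a subgroup $\Gamma'$ of finite index with a two-dimensional torus of unitary characters such that, for almost every $\chi$ in this torus, $\Delta_\chi$ has no eigenvalue in $[1,\infty)$.
\end{theorem}

\begin{theorem}\label{B}
Let $n\geq3$. Every non-uniform arithmetic lattice in the isometry group of $\Hy^n$ is commensurable to a lattice $\Gamma'$ with a $d$-dimensional torus of unitary characters such that, for almost every $\chi$ in this torus, $\Delta_\chi$ has no eigenvalue in $[d^2/4,\infty)$.
\end{theorem}

The cuspidal spectrum is discrete, so in both cases the cusp forms span a finite-dimensional space. Induction from $\Gamma'$ to $\Gamma$ does not change the twisted Laplacian. Hence Theorem~\ref{A} gives a unitary representation of $\Gamma$ itself without embedded eigenvalues. For some manifolds no covering is needed and no cusp form survives.

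\begin{theorem}\label{C}
Let $M$ be the complement in $S^3$ of a closed chain link with at least five components, and let $\fa$ be a cusp of $M$. For almost every unitary character of $\pi_1(M)$ that is trivial at $\fa$, there is no nonzero Maass cusp form.
\end{theorem}

These results concern almost all characters. They do not decide the question for any specific character, and in particular not for the trivial one.

We outline the proof. A cusp form that exists for many characters lies on an analytic branch of cusp forms. We follow this branch to a character that becomes trivial at some additional cusps. A transversality condition, which we call \emph{visibility}, forces the eigenvalue to be a convergent Puiseux series in the parameter $t$ near that character. The condition of decay in the additional cusps, however, involves Bessel functions $K_\nu(cty)$, which are ramified at $t=0$. Continuation around $t=0$ turns this self-adjoint condition into a strictly dissipative one, while the eigenvalue returns to its real value. So the Fourier terms in question vanish identically. By moving the character further we reach every Fourier term of one cusp.

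Several ingredients are known. Opening and closing cusps by a character goes back to Selberg \cite{Se} and Phillips--Sarnak \cite{PS2}. Bruggeman \cite{Br} developed analytic families of automorphic forms in which finitely many Fourier terms are left free, and studied their singular behavior when a cusp opens. Our confined operators are a variant of the pseudo-Laplacians of \cite{CV}. The congruence argument in Section~\ref{sec:arith} follows Millson \cite{Mi}.

Section~\ref{sec:prelim} contains the background material and Section~\ref{sec:open} the continuation argument. In Section~\ref{sec:crit} we deduce a general criterion. Theorems~\ref{B} and~\ref{A} are proved in Sections~\ref{sec:arith} and~\ref{sec:klein}. The final section treats the example of Theorem~\ref{C}.

\section{Elements of the spectral theory of twisted Laplacians}\label{sec:prelim}

Throughout Sections~\ref{sec:prelim}--\ref{sec:crit}, $M=\Gamma\backslash\Hy^n$ is a non-compact hyperbolic manifold of finite volume whose cusp stabilizers $\Gamma_\fc$ consist of translations. We fix disjoint cusp neighborhoods
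\[
(\R^d/\Lambda_\fc)\times(\tfrac12,\infty),\qquad ds^2=y^{-2}(dx^2+dy^2),
\]
and extend $y$ to a positive smooth function on $M$.

\subsection{Families of twists}

A \emph{family of twists} is a real vector space $\ft$ spanned by finitely many closed real $1$-forms with integral periods, such that each $\omega\in\ft$ equals a constant form $\omega_\fc\cdot dx$ in the neighborhood of each cusp $\fc$. The characters
\[
\chi_\omega(\gamma)=\exp\Bigl(2\pi i\int_\gamma\omega\Bigr),\qquad \omega\in\ft,
\]
form a torus. Multiplication by $\exp(2\pi i\int\omega)$ on $\Hy^n$ identifies $\Delta_{\chi_\omega}$ with the operator
\[
\Delta_\omega=(d+2\pi i\omega)^*(d+2\pi i\omega)
\]
on functions on $M$. We use this identification without further comment.

A cusp $\fc$ is \emph{fixed} if $\omega_\fc=0$ for all $\omega\in\ft$. Otherwise it is \emph{moving}.

\subsection{Fourier modes}

A \emph{mode} is a pair $j=(\fc,k)$ with $k$ in the dual lattice $\Lambda_\fc^*$. Its \emph{frequency} is $\xi_j(\omega)=k+\omega_\fc$. We write $u_j(y)$ for the Fourier coefficient of $u$ in the cusp $\fc$ with respect to the $L^2$-normalized exponential $e^{2\pi ik\cdot x}$. The cusp neighborhoods contribute
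\begin{equation}\label{eq:energy}
\sum_j\int_{1/2}^\infty\bigl(y^2|u_j'|^2+4\pi^2|\xi_j(\omega)|^2y^2|u_j|^2\bigr)\frac{dy}{y^{d+1}}
\end{equation}
to the quadratic form $q_\omega(u)=\|du+2\pi i\omega u\|^2$. If $\Delta_\omega u=\lambda u$, then $f=u_j$ solves
\begin{equation}\label{eq:ode}
-y^2f''+(d-1)yf'+4\pi^2|\xi_j(\omega)|^2y^2f=\lambda f.
\end{equation}
Write $\lambda=d^2/4-\nu^2$. For nonzero frequency, the square-integrable solutions of \eqref{eq:ode} are the multiples of $y^{d/2}K_\nu(2\pi|\xi_j(\omega)|y)$.

A cusp is \emph{singular} for $\omega$ if it has a mode of frequency zero, that is, if $\chi_\omega$ is trivial on its stabilizer. A \emph{cusp form} is an $L^2$-eigenfunction all of whose modes of frequency zero vanish. For $\lambda\geq d^2/4$ and frequency zero, \eqref{eq:ode} has no nonzero square-integrable solution. Hence every $L^2$-eigenfunction with $\lambda\geq d^2/4$ is a cusp form.

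Let $J_0$ be the set of modes $(\fa,0)$ with $\fa$ fixed. The \emph{opening loci} are the nonempty sets
\[
L_{\fc,k}=\{\omega\in\ft\mid\omega_\fc=-k\},\qquad \fc\text{ moving},\ k\in\Lambda_\fc^*.
\]
They form a locally finite family of proper affine subspaces of $\ft$. We denote the complement of their union by $\ft^\circ$.

\subsection{Eisenstein series and visibility}

In the hyperboloid model, let $v_\fc$ be a null vector representing the cusp $\fc$. For $s>d$ and $\fc$ singular for $\chi=\chi_\omega$, the Eisenstein series
\[
E_\fc(z,s)=\sum_{\gamma\in\Gamma_\fc\backslash\Gamma}\chi(\gamma)^{-1}|\langle v_\fc,\gamma z\rangle|^{-s}
\]
converges absolutely and has eigenvalue $s(d-s)<0$. Its constant term at $\fc$ contains a nonzero multiple of $y^s$. Its constant term at a singular cusp $\fa\neq\fc$ is
\begin{equation}\label{eq:D}
c_\fa(s)D_{\fa\fc}(s,\chi)\,y^{d-s},\qquad
D_{\fa\fc}(s,\chi)=\sum_{\gamma\in\Gamma_\fc\backslash\Gamma/\Gamma_\fa}\chi(\gamma)^{-1}|\langle v_\fc,\gamma v_\fa\rangle|^{-s},
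\end{equation}
with $c_\fa(s)>0$. This series also converges absolutely.

Call a solution of $\Delta_\omega u=s(d-s)u$ \emph{tame} if it is square-integrable once its modes of frequency zero are removed. The tame solutions are exactly the linear combinations of Eisenstein series. Indeed, subtracting the combination with the same $y^s$-terms leaves an $L^2$-solution with negative eigenvalue, which is zero.

\begin{defi}
A twist $\omega\in\ft$ is \emph{visible} if, for some $s>d$, every tame solution with vanishing $J_0$-modes is zero.
\end{defi}

For a set $\cB$ of singular moving cusps, let $D_\cB(s,\chi)$ be the matrix with entries $D_{\fa\fc}(s,\chi)$, with rows indexed by the fixed cusps $\fa$ and columns by $\fc\in\cB$. Then $\omega$ is visible if and only if $D_\cB(s,\chi_\omega)$ is injective for some $s>d$, where $\cB$ consists of all moving cusps that are singular for $\omega$.

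For an opening locus $L$, let $\cB(L)$ be the set of moving cusps that are singular at every point of $L$.

\begin{lemma}\label{lem:visible}
If $D_{\cB(L)}(s,\chi_\omega)$ is injective for one $\omega\in L$ and one $s>d$, then almost every point of $L$ is visible.
\end{lemma}

\begin{proof}
For almost every $\omega\in L$, the singular moving cusps are exactly those in $\cB(L)$. Each maximal minor of $D_{\cB(L)}(s,\chi_\omega)$ is a general Dirichlet series in $s$. Its coefficients are finite linear combinations of values of $\chi_\omega$, so they are real-analytic on $L$. By assumption some coefficient of some minor is not identically zero. It is then nonzero almost everywhere. At those points the minor is nonzero for large $s$.
\end{proof}

\subsection{Confined operators and branches}

Let $\cD=\{u\in H^1(M)\mid yu\in L^2(M)\}$. This Hilbert space embeds compactly into $L^2(M)$. For a finite set $J$ of modes and $\kappa>0$ we define on $\cD$
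\begin{equation}\label{eq:conf}
q^J_\omega(u)=q_\omega(u)+\kappa\sum_{j\in J}\int_1^\infty y^2|u_j|^2\frac{dy}{y^{d+1}}.
\end{equation}
Since $|\omega|=O(y)$, this is a bounded form on $\cD$, and it is polynomial in $\omega$.

Suppose that $J$ contains all modes of frequency zero. The other frequencies are bounded away from zero, so \eqref{eq:energy} shows that $q_\omega^J(u)+\|u\|^2$ is equivalent to $\|u\|_\cD^2$. The associated self-adjoint operators $A^J_\omega$ therefore have compact resolvent. They form an analytic family of type (B) in the sense of \cite[Chapter~VII]{Ka}.

Let $t\mapsto\omega(t)$ be an affine map from an open interval $I$ to $\ft$. A \emph{$J$-branch} on $I$ is a real-analytic map $(\lambda,u)\colon I\to\R\times\cD$ with $u\not\equiv0$ such that
\[
\Delta_{\omega(t)}u(t)=\lambda(t)u(t),\qquad u(t)_j=0\quad(j\in J).
\]

\begin{lemma}\label{lem:branch}
Suppose that $J$ contains every mode whose frequency vanishes somewhere on $\omega(I)$. Then, for all $t\in I$ outside a countable set, each $L^2$-eigenfunction of $\Delta_{\omega(t)}$ with vanishing $J$-modes is a linear combination of values at $t$ of $J$-branches that have the same eigenvalue at $t$.
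\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection of $L^2(M)$ onto the $J$-modes over $y>1$. The eigenfunctions in question are the eigenfunctions of $A^J_{\omega(t)}$ that lie in $\ker P$.

By the Rellich--Kato theorem \cite[VII, \S\S3.5 and 4.8]{Ka}, there is an orthonormal basis of eigenfunctions $\varphi_i(t)$ with eigenvalues $\lambda_i(t)$, all analytic on $I$. Group the indices by equality of the functions $\lambda_i$. The groups are finite, and different groups have different eigenvalues outside a countable set.

For each group, the Gram matrix of the vectors $P\varphi_i(t)$ is analytic on $I$. By Cramer's rule, its kernel is spanned outside a discrete set by vectors that are analytic on all of $I$. These vectors give the branches.
\end{proof}

\section{Opening of cusps}\label{sec:open}

We set
\[
\cR=\{d^2/4-\nu^2\mid\nu\in\Q\setminus\Z\}.
\]
This is a countable subset of $(-\infty,d^2/4)$.

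Throughout this section, $\omega(t)=\omega_0+t\omega_1$ is a line in $\ft$ with $\omega(t)\in\ft^\circ$ for $0<|t|\leq\varepsilon$. Let $J_1$ be the set of modes at moving cusps that have frequency zero at $\omega_0$, and put $J=J_0\cup J_1$. For $j\in J_1$ we have $\xi_j(\omega(t))=t\eta_j$ with $\eta_j\neq0$.

\begin{prop}\label{prop:open}
Suppose that $\omega_0$ is visible. Let $(\lambda,u)$ be a $J_0$-branch on $(0,\varepsilon)$ such that $\lambda$ takes a value outside $\cR$. Then $u(t)_j=0$ for all $j\in J_1$ and all $t\in(0,\varepsilon)$.
\end{prop}

\begin{proof}
\emph{Step 1: The eigenvalue stays bounded.}
For $j\in J$ and $t>0$, the derivative of $|\xi_j(\omega(t))|^2$ is nonnegative. For $j\notin J$ the frequencies are uniformly bounded away from zero, so this derivative is at least $-C|\xi_j(\omega(t))|^2$. On the compact part of $M$ the form $\omega_1$ is bounded. By \eqref{eq:energy},
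\[
\frac{d}{dt}q_{\omega(t)}(w)\geq-C\bigl(q_{\omega(t)}(w)+\|w\|^2\bigr)\qquad(w\in\cD).
\]
The first variation formula gives $\lambda'\geq-C(\lambda+1)$. Hence $e^{Ct}(\lambda+1)$ is nondecreasing, and $\lambda$ is bounded as $t\downarrow0$. We shrink $\varepsilon$ and choose $\kappa>\sup\lambda$ in \eqref{eq:conf}.

\smallskip
\emph{Step 2: The eigenvalue is a Puiseux series.}
For $i=0,1$ let
\[
\cD_i=\{w\in\cD\mid w_j(1)=0\text{ for }j\in J_i\}.
\]
Define a map from $\cD_0$ to the antidual of $\cD_1$ by
\begin{equation}\label{eq:F}
F(t,\mu)w=q^J_{\omega(t)}(w,\cdot)-\mu\langle w,\cdot\rangle_{L^2},
\end{equation}
extended polynomially to complex $t$. For small $|t|$ and all $\mu\in\C$, this is a holomorphic family of Fredholm operators. A Schur complement reduces such a family locally to a finite matrix. So the set $\mathcal S$ on which $F$ has nonzero kernel is analytic.

We describe the kernel for real $t$ and $\mu<\kappa$. An element $w$ of the kernel solves the eigenvalue equation of $A^J_{\omega(t)}$, except that $w_j'$ may jump at $y=1$ for $j\in J_1$. Since $\mu<\kappa$, for $j\in J$ the confined mode equation on $(1,\infty)$ has a unique solution of finite energy with a given value at $1$. In particular, the $J_0$-modes of $w$ vanish on $(1,\infty)$, and hence identically.

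Now replace the $J_1$-modes of $w$ on $(1,\infty)$ by the continuations of their restrictions to $(\frac12,1)$ as solutions of \eqref{eq:ode}. This maps $\ker F(t,\mu)$ injectively into the solutions of $\Delta_{\omega(t)}\widehat w=\mu\widehat w$. For $t=0$ and $\mu<0$ these solutions are tame. Visibility thus gives $\ker F(0,\mu)=0$ for some $\mu$, so $\mathcal S\cap\{t=0\}$ is discrete.

Conversely, replace the $J_1$-modes of $u(t)$ on $(1,\infty)$ by the confined solutions with the same value at $1$. The result lies in $\ker F(t,\lambda(t))$. Hence $(t,\lambda(t))\in\mathcal S$ for small $t>0$.

The accumulation set of $\lambda(t)$ as $t\downarrow0$ is nonempty by Step~1. It is also connected and discrete, so it is a single point $\lambda_0$. Near $(0,\lambda_0)$, the set $\mathcal S$ lies in the zero set of a holomorphic function that does not vanish identically on $\{t=0\}$. By the theorems of Weierstrass and Puiseux, there are an integer $m\geq1$ and a function $\mu$, holomorphic near $0$, with
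\[
\lambda(\tau^m)=\mu(\tau)\qquad\text{for small }\tau>0.
\]

\smallskip
\emph{Step 3: Continuation around $\tau=0$.}
For small complex $\tau\neq0$, the kernel of $F(\tau^m,\mu(\tau))$ has a basis $w^1(\tau),\dots,w^p(\tau)$ that is holomorphic in $\tau$. For $c\in\C^p$ put $w=\sum c_iw^i(\tau)$ and
\[
C(\tau)c=\bigl(w_j(1),\,w_j'(1^-)\bigr)_{j\in J_1}.
\]
On $(\frac12,1)$ the functions $w_j$ solve \eqref{eq:ode} with coefficients holomorphic in $\tau$. Hence the matrix $C(\tau)$ is holomorphic. Its rank is a constant $\rho$ for small $\tau\neq0$.

Write $\tau=e^z$, with $z$ in a left half-plane, and define
\[
k_j(y;z)=y^{d/2}K_\nu\bigl(2\pi|\eta_j|e^{mz}y\bigr),\qquad\nu^2=d^2/4-\mu(e^z).
\]
Here $K_\nu$ is taken on the Riemann surface of the logarithm. It is even and entire in $\nu$, so $k_j$ is holomorphic in $z$. It is a nonzero solution of the same equation as $w_j$. Let $B(z)c\in\C^{J_1}$ be the vector of the Wronskians of $w_j$ and $k_j(\cdot\,;z)$ at $y=1^-$.

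We have $\ker C(e^z)\subseteq\ker B(z)$. Therefore $\rank B(z)<\rho$ if and only if some $w\in\ker F(e^{mz},\mu(e^z))$ satisfies
\begin{equation}\label{eq:bk}
w_j=b_j\,k_j(\cdot\,;z)\ \text{ on }(\tfrac12,1)\text{ for all }j\in J_1,\qquad(b_j)_{j\in J_1}\neq0.
\end{equation}

Assume that the proposition fails. By analyticity, the $J_1$-modes of $u(t)$ are then not all zero for $t$ outside a discrete subset of $(0,\varepsilon)$. They are square-integrable, so \eqref{eq:bk} is solvable for the corresponding real $z$. Thus all $\rho\times\rho$ minors of $B$ vanish identically in the half-plane.

In particular, \eqref{eq:bk} is solvable at $z+2\pi i$ for real $z$. There the parameters $t=e^{mz}$ and $\lambda(t)$ are real again. We obtain $w\in\ker F(t,\lambda(t))$ with
\begin{equation}\label{eq:turned}
w_j(y)=b_j\,y^{d/2}G(2\pi|\eta_j|ty)\ \text{ on }(\tfrac12,1),\qquad G(x)=K_\nu(e^{2\pi im}x),
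\end{equation}
and $(b_j)\neq0$.

\smallskip
\emph{Step 4: Conservation of flux.}
Let $t$ and $\mu<\kappa$ be real and $w\in\ker F(t,\mu)$. Integration by parts gives
\[
q^J_{\omega(t)}(w)-\mu\|w\|^2=\sum_{j\in J_1}\bigl(w_j'(1^-)-w_j'(1^+)\bigr)\overline{w_j(1)}.
\]
The left side is real. So is $w_j'(1^+)\overline{w_j(1)}$, because on $(1,\infty)$ the function $w_j$ is a multiple of a real solution. Hence
\begin{equation}\label{eq:flux}
\sum_{j\in J_1}\Ima\bigl(w_j'(1^-)\overline{w_j(1)}\bigr)=0.
\end{equation}

We evaluate this sum for \eqref{eq:turned}. Since $\nu^2$ is real, $K_\nu$ is real on the positive axis, and $\overline{G(x)}=K_\nu(e^{-2\pi im}x)$. We use the formulas \cite[10.34.2 and 10.28.2]{DLMF}:
\begin{equation}\label{eq:mono}
K_\nu(e^{l\pi i}x)=e^{-l\pi i\nu}K_\nu(x)-\pi i\,\frac{\sin l\pi\nu}{\sin\pi\nu}\,I_\nu(x),\qquad K_\nu I_\nu'-K_\nu'I_\nu=\frac1x.
\end{equation}
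With $l=\pm2m$ they yield
\[
x\Ima\bigl(G'(x)\overline{G(x)}\bigr)=-\frac\pi2\,\frac{\sin4\pi m\nu}{\sin\pi\nu},
\]
where the quotient is extended continuously to integral $\nu$. This value does not depend on $x$. So \eqref{eq:flux} becomes
\[
\frac{\sin4\pi m\nu}{\sin\pi\nu}\sum_{j\in J_1}|b_j|^2=0.
\]
It follows that $\nu\in\frac1{4m}\Z\setminus\Z$. Thus $\lambda(t)\in\cR$ for all small $t>0$. As $\cR$ is countable and $\lambda$ is analytic, $\lambda$ is a constant in $\cR$. This contradicts the hypothesis.
\end{proof}

When only one cusp opens, constant eigenvalues can be treated as well. We need this only for Theorem~\ref{C}.

\begin{lemma}\label{lem:flat}
Suppose that $J_1=\{j\}$, and let $\lambda\geq0$. It is impossible that, for almost every $t\in(-\varepsilon,\varepsilon)$, the twist $\omega(t)$ has a cusp form with eigenvalue $\lambda$ and nonzero mode $j$.
\end{lemma}

\begin{proof}
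Assume the contrary. We use the constructions of the previous proof with $\kappa>\lambda$, $m=1$ and $\mu\equiv\lambda$. By \eqref{eq:flux}, the Cauchy data $(1,i)$ do not occur for real $t$, so $\rho=1$. The cusp forms for $t>0$ show that $B\equiv0$.

Now take $\Ima z=\pi$. For small $t<0$, the mode $j$ of every element of $\ker F(t,\lambda)$ is then, on $(\frac12,1)$, a multiple of $y^{d/2}K_\nu(e^{\pi i}2\pi|t\eta_j|y)$. The cusp forms for $t<0$ give elements whose mode $j$ is a nonzero multiple of $y^{d/2}K_\nu(2\pi|t\eta_j|y)$. By \eqref{eq:mono} with $l=1$, these two functions are linearly independent. This is a contradiction.
\end{proof}

\section{Disappearance of cusp forms}\label{sec:crit}

\begin{thm}\label{thm:crit}
Let $\ft$ be a family of twists on $M$ with the following properties.
\begin{enumerate}
\item[(i)] There is a cusp $\fb$ for which the map $\ft\to\R^d$, $\omega\mapsto\omega_\fb$, is surjective.
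\item[(ii)] For each opening locus $L$ there are $\omega\in L$ and $s>d$ such that $D_{\cB(L)}(s,\chi_\omega)$ is injective.
\end{enumerate}
Then, for almost every $\omega\in\ft$, every nonzero cusp form has its eigenvalue in $\cR$. In particular, $\Delta_\omega$ has no eigenvalue in $[d^2/4,\infty)$.
\end{thm}

\begin{proof}
Fix $k\in\Lambda_\fb^*$ and put $j=(\fb,k)$. Let $Z_k$ be the set of $\omega\in\ft^\circ$ that have a cusp form with eigenvalue outside $\cR$ and nonzero mode $j$. It is the projection of a Borel subset of $\ft\times\R\times\cD$, hence Lebesgue measurable. We show that it is a null set.

By (i), the locus $L_{\fb,k}$ is nonempty. By (ii) and Lemma~\ref{lem:visible}, almost every point of each opening locus is visible. Choose a visible point $\omega_0\in L_{\fb,k}$.

Consider a ray $\omega(t)=\omega_0+t\omega_1$, $t>0$. For almost every direction $\omega_1$, it misses the loci that contain $\omega_0$ and the loci of codimension at least two, and it meets the remaining loci only in visible points. Fix such a direction. Let $t_1<t_2<\cdots$ be the discrete set of meeting times, and put $t_0=0$. Let $I_i$ be the component of $(0,\infty)\setminus\{t_1,t_2,\dots\}$ with left endpoint $t_i$.

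Call a branch \emph{ordinary} if its eigenvalue takes a value outside $\cR$. Its eigenvalue then lies outside $\cR$ for all but countably many $t$. We claim that the mode $j$ vanishes on every ordinary $J_0$-branch on $I_i$. By Lemma~\ref{lem:branch}, the claim for $I_i$ implies
\begin{equation}\label{eq:count}
\omega(t)\notin Z_k\quad\text{for all but countably many }t\in I_i.
\end{equation}

For $i=0$ the claim follows from Proposition~\ref{prop:open}, since $j$ has frequency zero at $\omega_0$.

Suppose that it holds for $I_{i-1}$, and let $(\lambda,u)$ be an ordinary $J_0$-branch on $I_i$. Let $J$ be the set of modes of frequency zero at $\omega(t_i)$, and let $I$ be a small open interval around $t_i$. By Proposition~\ref{prop:open}, the $J$-modes of $u$ vanish. By Lemma~\ref{lem:branch}, for all but countably many $t\in I\cap I_i$, the function $u(t)$ is a combination of values of ordinary $J$-branches on $I$. These branches consist of cusp forms. By \eqref{eq:count} for $I_{i-1}$, their mode $j$ vanishes at uncountably many points, and hence on all of $I$. So $u(t)_j$ vanishes for uncountably many $t$, and hence identically. This proves the claim.

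By \eqref{eq:count} and integration in polar coordinates around $\omega_0$, the set $Z_k$ is null. If $\omega\in\ft^\circ$ lies in no $Z_k$, then a cusp form with eigenvalue outside $\cR$ vanishes in the neighborhood of $\fb$. Eigenfunctions on $\Hy^n$ are real-analytic, so it is zero.
\end{proof}

\section{Arithmetic lattices}\label{sec:arith}

In this section we prove Theorem~\ref{B}. We place the twist on one half of a manifold with a mirror symmetry. The other half then provides visibility.

\subsection{Hypersurfaces in a congruence cover}

Up to conjugacy and commensurability, a non-uniform arithmetic lattice is the integral orthogonal group of an isotropic rational quadratic form of signature $(n,1)$; see \cite[Section~6.4]{Mo}. We may take this form to be
\[
a_1x_1^2+\dots+a_dx_d^2+2x_nx_{n+1}\qquad\text{on }\mathcal L=\Z^{n+1},
\]
with positive integers $a_i$. Let $e_1,\dots,e_{n+1}$ be the standard basis and $\mathcal L^*$ the dual lattice. Let $O$ be the group of isometries of $\mathcal L$ that preserve $\Hy^n$. It contains the reflections in the hyperplanes $H_i=e_i^\perp$, $1\leq i\leq d$.

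Choose a loxodromic element of $O$ whose fixed points lie on none of the spheres $\partial H_i$. Applying a high power of it to $e_1$ gives a vector $e_0$ such that the closure of $H_0=e_0^\perp$ in $\Hy^n\cup\partial\Hy^n$ is disjoint from the closures of $H_1,\dots,H_d$. Put $a_0=a_1$.

For a large even integer $m$ let
\[
\Gamma_m=\{\gamma\in O\mid(\gamma-1)\mathcal L^*\subseteq m\mathcal L\}.
\]
This is a neat normal subgroup of finite index in $O$. Thus it is torsion-free, and its cusp stabilizers consist of translations.

Let $\gamma,\gamma'\in\Gamma_m$ and $0\leq i,l\leq d$, and suppose that the closures of $\gamma H_i$ and $\gamma'H_l$ meet. Then $|\langle\gamma e_i,\gamma'e_l\rangle|\leq\sqrt{a_ia_l}$. This inner product is congruent to $\langle e_i,e_l\rangle$ modulo $m$. As $m$ is large,
\begin{equation}\label{eq:inner}
\langle\gamma e_i,\gamma'e_l\rangle=\langle e_i,e_l\rangle.
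\end{equation}
Consequently, the image $\Sigma_i$ of $H_i$ in $\Gamma_m\backslash\Hy^n$ is an embedded, co-oriented, totally geodesic hypersurface of finite volume. For $i\geq1$, the hypersurfaces $\Sigma_0$ and $\Sigma_i$ are disjoint and enter no common cusp.

\begin{lemma}\label{lem:once}
If $\Sigma_i$, $i\geq1$, enters a cusp, then the stabilizer of this cusp contains a translation that has intersection number $\pm1$ with $\Sigma_i$ and $0$ with each $\Sigma_l$, $l\neq i$.
\end{lemma}

\begin{proof}
Let the cusp be represented by a primitive null vector $v\in\mathcal L$, and let $e\in\Gamma_me_i$ be orthogonal to $v$. The map
\[
p(x)=x+m\langle x,e\rangle v-m\langle x,v\rangle e-\tfrac12m^2a_i\langle x,v\rangle v
\]
is a translation in $\Gamma_m$ that fixes $v$, and $p(e)=e+ma_iv$.

By \eqref{eq:inner}, every element of $\Gamma_me_i$ orthogonal to $v$ has the form $e+tv$. Since $e_i/a_i\in\mathcal L^*$, we have $tv/a_i\in m\mathcal L$, so $t\in ma_i\Z$. Hence the lifts of $\Sigma_i$ through $v$ form a single orbit of $\langle p\rangle$. This gives the first intersection number.

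For $l\neq i$, any element of $\Gamma_me_l$ orthogonal to $v$ is orthogonal to $e$ by \eqref{eq:inner}; there is no such element for $l=0$. It is therefore fixed by $p$. This gives the other intersection numbers.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}

Cut $\Gamma_m\backslash\Hy^n$ along $\Sigma_0$, and let $N$ be the component that contains the cusp $\fb$ represented by $e_{n+1}$. The connected hypersurfaces $\Sigma_1,\dots,\Sigma_d$ all enter $\fb$, so they lie in $N$.

Let $M=N\cup N'$ be the double of $N$, with mirror symmetry $r$. Its group $\Gamma'$ is generated by elements of $\Gamma_m$ and by products of two reflections in $\Gamma_m$-translates of $H_0$. These products lie in $\Gamma_m$, because $\Gamma_m$ is normal in $O$. As $M$ has finite volume, $\Gamma'$ has finite index in $\Gamma_m$.

Take the cusp neighborhoods sufficiently small. Represent the class dual to $\Sigma_i\subset N$ by a closed form $\omega_i$ on $M$ that is constant in the cusp neighborhoods and vanishes on $N'$. This is possible because $\Sigma_i$ shares no cusp with $\partial N$. Let $\ft$ be the span of $\omega_1,\dots,\omega_d$. Every cusp that meets $N'$ is fixed.

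Lemma~\ref{lem:once}, applied at $\fb$, gives property (i) of Theorem~\ref{thm:crit}. The lemma also shows that if a cusp is singular for $\sum\alpha_i\omega_i$, then $\alpha_i\in\Z$ for each $\Sigma_i$ that enters it. Setting the other $\alpha_i$ to zero, we see that every opening locus contains a form with trivial character. For property (ii) it thus suffices to show that the trivial character is visible.

Let $\lambda<0$, and let $u$ be a tame solution of $\Delta u=\lambda u$ with vanishing $J_0$-modes. On $N'$, the function $u$ and its gradient decay exponentially in $y$, whereas $u\circ r$ and its gradient grow at most polynomially. On $\partial N'$, the functions $u$ and $u\circ r$ have the same values and opposite normal derivatives. Applying Green's formula on $N'$ twice, we get
\begin{align*}
0&=\int_{\partial N'}\bigl(\partial_{\mathbf n}u\cdot\overline{u\circ r}-u\cdot\partial_{\mathbf n}\overline{u\circ r}\bigr)
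=2\Rea\int_{\partial N'}\overline u\,\partial_{\mathbf n}u\\
&=2\int_{N'}\bigl(|du|^2-\lambda|u|^2\bigr).
\end{align*}
So $u$ vanishes on $N'$, and hence on $M$. Theorem~\ref{thm:crit} now applies. \qed

\section{Kleinian groups}\label{sec:klein}

In this section we prove Theorem~\ref{A}. A general hyperbolic three-manifold need not contain a totally geodesic surface, so we obtain visibility from subgroup separability instead. We may assume that $\Gamma$ is torsion-free and preserves orientation. We use the following results.

\begin{enumerate}
\item[(F1)] $\Gamma$ contains the fundamental group $S$ of a closed orientable surface as a quasi-Fuchsian subgroup without parabolic elements (Masters--Zhang; see \cite{BC}).
\item[(F2)] Each cusp stabilizer has a subgroup $P$ of finite index such that $\langle S,P\rangle$ is geometrically finite and is the free product $S*P$ \cite{MP}.
\item[(F3)] Every geometrically finite subgroup of $\Gamma$ is a retract of a subgroup of finite index \cite{Wi,CDW}.
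\item[(F4)] In a finitely generated Kleinian group, finitely generated subgroups, and products of two such subgroups, are closed in the profinite topology \cite{MM}.
\end{enumerate}

\subsection{The family of twists}

By (F1)--(F3), a subgroup of finite index in $\Gamma$ contains $S*P$ and maps onto $P\cong\Z^2$ by a homomorphism that is the identity on $P$ and trivial on $S$. By (F4) and Scott's criterion \cite{Sc}, there is a further finite cover $M_1=\Gamma_1\backslash\Hy^3$ in which $S$ is represented by an embedded closed surface $\Sigma$.

Thus $M_1$ has two integral cohomology classes that vanish on $\Sigma$ and are linearly independent on some cusp $\fb$. We represent them by closed forms $\omega_1,\omega_2$ that are constant in the cusp neighborhoods and vanish near $\Sigma$.

Let $N$ be the component of $M_1\setminus\Sigma$ that contains $\fb$. Let $G\subset\Gamma_1$ be the stabilizer of a lift of $N$ to $\Hy^3$. It is finitely generated. The lift of $N$ lies on one side of a lift of $\Sigma$, so the domain of discontinuity $\Omega$ of $G$ is nonempty.

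Suppose that $G\subset\Gamma'\subset\Gamma_1$ and that $\Gamma'$ has finite index. Then $N$ embeds in $M=\Gamma'\backslash\Hy^3$. Extend $\omega_1|_N$ and $\omega_2|_N$ by zero to $M$. The extensions have integral periods, because an arc in $N$ with both ends on $\Sigma$ can be closed up inside $\Sigma$. They span a family of twists $\ft$ with property (i) of Theorem~\ref{thm:crit}.

All cusps of $M$ outside $N$ are fixed. The opening loci $L$, the sets $\cB(L)$ and the restrictions $\chi_\omega|_G$ do not depend on $\Gamma'$. Modulo $\Z\omega_1+\Z\omega_2$ there are only finitely many opening loci. It remains to choose $\Gamma'$ such that property (ii) holds for these.

\subsection{Proof of Theorem~\ref{A}}

Fix $s>2$, an opening locus $L$ and a point $\omega\in L$. Put $\chi=\chi_\omega$. For $\fc\in\cB(L)$, choose $v_\fc$ at a cusp of the lift of $N$. For a null vector $v$ over $\Omega$ let
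\[
F_\fc(v)=\sum_{\gamma\in\Gamma_\fc\backslash G}\chi(\gamma)^{-1}|\langle v_\fc,\gamma v\rangle|^{-s}.
\]

\begin{lemma}
The functions $F_\fc$, $\fc\in\cB(L)$, are continuous and linearly independent.
\end{lemma}

\begin{proof}
Use the upper half-space model with $\infty\in\Omega$. Let $E^G_\fc$ be the Eisenstein series with $G$ in place of $\Gamma$. For given constants $b_\fc$ there is a finite complex measure $\sigma$ on the limit set of $G$ such that
\begin{align*}
\sum b_\fc E^G_\fc(x,y)&=y^s\int\bigl(|x-x'|^2+y^2\bigr)^{-s}\,d\sigma(x'),\\
\sum b_\fc F_\fc(x)&=\int|x-x'|^{-2s}\,d\sigma(x'),
\end{align*}
with a suitable normalization of the null vector over $x$. This shows continuity.

Suppose that the second sum vanishes on $\Omega$. The Euclidean Laplacian on $\R^2$ maps $|x|^{-2s}$ to $4s^2|x|^{-2s-2}$. Hence $\int|x-x'|^{-2s-2l}\,d\sigma(x')=0$ on $\Omega\setminus\{\infty\}$ for all $l\geq0$. Expanding in $y^2$, we see that the first sum vanishes on an open set, and so everywhere. In the cusp $\fc$ it equals a nonzero constant times $b_\fc y^s$, plus a bounded term. Thus all $b_\fc$ vanish.
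\end{proof}

The parabolic fixed points of $\Gamma_1$ are dense in $\Omega$. By the lemma, we find null vectors $v_1,\dots,v_h$ over such points, $h=\#\cB(L)$, with
\begin{equation}\label{eq:det}
\det\bigl(F_\fc(v_i)\bigr)_{i,\fc}\neq0.
\end{equation}
Let $P_i$ be the stabilizer of $v_i$ in $\Gamma_1$. Then $P_i\cap G$ is trivial, since $v_i$ lies over $\Omega$.

Let $(K_l)$ be a decreasing cofinal sequence of normal subgroups of finite index in $\Gamma_1$, and put $\Gamma^{(l)}=GK_l$. By (F4), applied to $GP_i$, the orbits $\Gamma^{(l)}v_i$ decrease to $Gv_i$.

The orbit $\Gamma_1v_i$ contains at most one vector over each boundary point, and $Gv_i$ contains no vector over a parabolic fixed point of $G$. Hence, for large $l$, the cusp $\fa_i$ of $\Gamma^{(l)}\backslash\Hy^3$ represented by $v_i$ is not one of the finitely many cusps of $N$. It is therefore fixed.

For the group $\Gamma^{(l)}$, the series $D_{\fa_i\fc}(s,\chi)$ in \eqref{eq:D} is indexed by $\Gamma_\fc\backslash\Gamma^{(l)}v_i$. The terms indexed by $\Gamma_\fc\backslash Gv_i$ add up to $F_\fc(v_i)$. By dominated convergence, the sum of the other terms tends to zero as $l\to\infty$. So \eqref{eq:det} shows that $D_{\cB(L)}(s,\chi)$ is injective for all large $l$.

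Only finitely many loci have to be considered. Thus Theorem~\ref{thm:crit} applies to $\Gamma'=\Gamma^{(l)}$ for large $l$. \qed

\section{A detailed example}\label{sec:example}

We prove Theorem~\ref{C}. Let $M$ be the complement of a closed chain with $p\geq5$ components, indexed by $\Z/p\Z$. It is hyperbolic by \cite[Theorem~5.1]{NR}. Neighboring components have linking number $\pm1$, and all other linking numbers are zero.

\subsection{The opening loci}

A class in $H^1(M,\R)$ is given by its periods $x_i$ on the meridians. Up to signs, its periods on the meridian and the longitude of the $i$-th component are $x_i$ and $x_{i-1}\pm x_{i+1}$.

Let $\fa$ be the cusp with index $0$. The characters that are trivial at $\fa$ form a connected torus. It comes from the family $\ft$ with free coordinates $x_1,\dots,x_{p-2}$, where $x_0=0$ and $x_{p-1}=\pm x_1$. The periods at the other cusps are
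\[
\begin{array}{ll}
(x_1,\ x_2)&\text{for }i=1,\\
(x_i,\ x_{i-1}\pm x_{i+1})&\text{for }2\leq i\leq p-3,\\
(x_{p-2},\ x_{p-3}\pm x_1)&\text{for }i=p-2,\\
(x_1,\ x_{p-2})&\text{for }i=p-1.
\end{array}
\]
Each pair maps $\Z^{p-2}$ onto $\Z^2$. Hence property (i) of Theorem~\ref{thm:crit} holds for every cusp $\fb\neq\fa$. Moreover, every opening locus has codimension two and contains a form with trivial character.

The pairs span distinct planes, as one sees from the coordinate functions that these planes contain. So $\cB(L_{\fc,k})=\{\fc\}$. At the trivial character, the single matrix entry $D_{\fa\fc}(s,1)$ is a sum of positive terms. This gives property (ii).

\subsection{Proof of Theorem~\ref{C}}

Assume that nonzero cusp forms exist for a set of twists of positive measure. Fix $\fb\neq\fa$. By Theorem~\ref{thm:crit} and countability, there are $\lambda\in\cR$ and $j=(\fb,k)$ such that the following holds for a set of $\omega\in\ft^\circ$ of positive measure:
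\begin{equation}\label{eq:flat}
\text{$\omega$ has a cusp form with eigenvalue $\lambda$ and nonzero mode $j$.}
\end{equation}

For $\omega\in\ft^\circ$, the cusp forms with eigenvalue $\lambda$ form the kernel of the operator \eqref{eq:F} with $J_1=\varnothing$ and $\mu=\lambda<\kappa$. This is an analytic Fredholm family on $\ft^\circ$, and $\ft^\circ$ is connected because the opening loci have codimension two. Hence the dimension of the kernel is constant almost everywhere. The same holds for the subspace of the kernel on which the mode $j$ vanishes. So \eqref{eq:flat} holds for almost every $\omega$.

Choose a point of $L_{\fb,k}$ that lies on no other opening locus. On almost every line through this point, \eqref{eq:flat} holds almost everywhere. This contradicts Lemma~\ref{lem:flat}. \qed

\end{document}
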